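# Free Entropy and Semicircular Divisors of Free Convolutions in Several Variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Z$ be the sum of $n$ freely independent $d$-tuples of bounded selfadjoint operators, none of which is too concentrated on an affine subspace. We prove that $Z$ has finite free entropy when $n\ge d+1$, and that this threshold is optimal for every $d$. If $n\ge 4d+5$, then $Z$ has finite free Fisher information. If $n\ge 8d+10$, then a semicircular family is an exact $\boxplus$-divisor of the law of $Z$. The summands may be finite dimensional, and no smoothness or smallness is assumed. As an application, we obtain a Khintchine decomposition in several variables in which all but boundedly many prime factors are concentrated.

## 1. Introduction

A classical theorem of Khintchine writes every probability measure as the convolution of an infinitely divisible law and countably many indecomposable ones. Classical convolution does not by itself make a law regular. The convolution of any number of finitely supported measures on $\mathbb R^d$ is finitely supported, has entropy $-\infty$, and has no Gaussian divisor.

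For one free random variable, Khintchine's theorem was proved by Williams [27] and by Chistyakov and Götze [7]. The resulting arithmetic is very different from the classical one, because free convolution regularizes. Cramér's theorem fails [4]. The free convolution of two compactly supported measures has a bounded density when their largest atoms have total mass less than one [2]. Regularity theorems of this kind supply the standard criteria for indecomposability [1, 5, 27].

These results rest on function theory in the half-plane, and they do not describe the joint law of a tuple. The regularity of a tuple is measured by Voiculescu's free entropies $\chi$ and $\chi^*$ and by the free Fisher information $\Phi^*$. The usual way to make $\chi^*$ and $\Phi^*$ finite is to add a free semicircular family [24]. Other examples are deformations of semicircular families, such as free Gibbs laws [10] and $q$-Gaussians [16]. The entropy $\chi^*$ is monotone along normalized free convolution powers [20], but monotonicity does not say when it becomes finite. We know of no earlier criterion, for $d\ge2$, under which a free sum of arbitrary singular tuples has finite free entropy.

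We have two aims. The first is to find the exact number of summands needed for finite entropy. The second is to show that a number of summands depending only on $d$ creates a semicircular divisor.

**Definition 1.1.** A $d$-tuple $X$ of selfadjoint elements of a tracial $W^*$-probability space is *well spread* if
$$\tau\Big(\bigwedge_{\ell\in W}\ker \ell(X)\Big)<1-\frac{\dim W}{d+1}$$
for every linear space $W$ of complex affine functions $\ell(x)=c_0+\sum c_ix_i$ with $1\le\dim W\le d$.

This holds, for instance, if $\ell(X)$ is injective for every $\ell\ne0$. A commuting tuple with law $\mu$ on $\mathbb R^d$ is well spread exactly when
$$\mu(L)<\frac{1+\dim L}{d+1}$$
for every proper affine subspace $L$. This condition is familiar from robust statistics [13]. The uniform measure on $d+2$ points in general position satisfies it.

**Theorem 1.2.** *Let $X^{(1)},\dots,X^{(n)}$ be freely independent, well spread $d$-tuples, and let $Z=X^{(1)}+\dots+X^{(n)}$.*

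1. *If $n\ge d+1$, then $\chi^*(Z)>-\infty$. If in addition each summand has matricial microstates, then $\chi(Z)>-\infty$.*
2. *If $n\ge 4d+5$, then $\Phi^*(Z)<\infty$.*
3. *If $n\ge 8d+10$, then $Z$ has the same law as $Z'+\sqrt t\,S$ for some $t>0$, where $S$ is a standard semicircular $d$-tuple and $Z'$ is a bounded selfadjoint $d$-tuple free from $S$.*

*For every $n\le d$ there are well spread summands, each a commuting tuple with finite spectrum, for which all of these conclusions fail.*

Thus (1) is sharp, and (2) and (3) have the correct order in $d$. We do not determine the best thresholds in (2) and (3).

The proof follows the pattern of Malliavin calculus. Independent unitary rotations of the summands take the place of Gaussian noise, and they are differentiated by means of Voiculescu's liberation derivation [25]. A single matrix $\Delta$ plays the role of the Malliavin matrix. We show that $\Delta$ has positive Fuglede–Kadison determinant when $n\ge d+1$ and is invertible when $n\ge4d+5$. Shlyakhtenko [19] used derivations in a related way to bound free entropy dimension from below. Other borrowed ideas are credited where they appear.

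Section 2 fixes terminology and records two lemmas. Section 3 contains the estimates on $\Delta$. Section 4 proves (1) and the optimality statement, and Section 5 proves (2) and (3). Section 6 gives applications, among them the Khintchine decomposition.

## 2. Background and Terminology for Free Convolution in Several Variables

Our general reference is [18]. A *law* is the joint distribution of a $d$-tuple of selfadjoint elements of a tracial $W^*$-probability space. The law of the sum of two free tuples is denoted by $\mu\boxplus\nu$, and its free cumulants are the sums of those of $\mu$ and $\nu$. We call $\nu$ a *divisor* of $\mu$ if $\mu=\nu\boxplus\rho$ for some law $\rho$. We write $\gamma_t$ for the law of $\sqrt t\,S$.

Given $(M,\tau)$, put $\mathcal N=M\bar\otimes M^{op}$ and $\tau_2=\tau\otimes\tau$. The product in $\mathcal N$ is $(a\otimes b)(u\otimes v)=au\otimes vb$. For a matrix $T$ over $\mathcal N$, the symbol $\tau_2(T)$ denotes the scalar matrix obtained by applying $\tau_2$ to each entry. We set $\operatorname{Tr}T=\sum_i\tau_2(T_{ii})$ and $\|T\|_2^2=\operatorname{Tr}T^*T$.

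Let $\partial_1,\dots,\partial_d$ be the free difference quotients. The free Fisher information is given by
$$\Phi^*(X)^{1/2}=\sup\Big\{\Big|\sum_j\tau_2\big((\partial_jp_j)(X)\big)\Big|:\ \sum_j\|p_j(X)\|_2^2\le1\Big\},\tag{2.1}$$
where the $p_j$ are polynomials. We use the following facts from [24].

1. If $X$ and $Y$ are free, then $\Phi^*(X+Y)\le\Phi^*(X)$ and $\chi^*(X+Y)\ge\chi^*(X)$.
2. If $S$ is free from $X$, then $\Phi^*(X+\sqrt tS)\le d/t$.
3. We have $\chi^*(X)>-\infty$ if and only if $\int_0^1\Phi^*(X+\sqrt tS)\,dt<\infty$.

Let $\mathbb H_N$ be the space of Hermitian $N\times N$ matrices, with the inner product given by the unnormalized trace. The microstates entropy [22] is
$$\chi(X)=\sup_{R}\ \inf_{m,\eta}\ \limsup_{N\to\infty}\Big(N^{-2}\log\operatorname{vol}\Gamma_R(X;m,\eta,N)+\frac d2\log N\Big).$$
Here $\Gamma_R(X;m,\eta,N)\subset\mathbb H_N^d$ consists of the tuples of norm at most $R$ whose moments of degree at most $m$ are within $\eta$ of those of $X$. One always has $\chi\le\chi^*$ [6].

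We now fix notation for the proof of Theorem 1.2. Let $A_k=W^*(X^{(k)})$, let $A_0=W^*(S)$, and let $M=A_0*A_1*\dots*A_n$. Put $Z_t=Z+\sqrt tS$. Define a $d\times n$ matrix $J$ over $\mathcal N$ by
$$J_{ik}=X_i^{(k)}\otimes1-1\otimes X_i^{(k)}.$$
Let $v_k$ be the $k$th column of $J$, and set
$$\Delta_k=v_kv_k^*,\qquad \Delta=JJ^*=\sum_{k=1}^n\Delta_k .$$

For $1\le k\le n$, let $\delta_k$ be the derivation of the algebraic free product that equals $a\mapsto a\otimes1-1\otimes a$ on $A_k$ and vanishes on the other $A_l$. Write $\delta=(\delta_1,\dots,\delta_n)$ and $\partial=(\partial_1,\dots,\partial_d)$ as rows. The chain rule gives
$$\delta\big(p(Z_t)\big)=(\partial p)(Z_t)\,J,\qquad t\ge0.\tag{2.2}$$

A *reduced word* is a product $a_1\cdots a_r$ with $a_j\in A_{k_j}$, $\tau(a_j)=0$ and $k_j\ne k_{j+1}$. The identity is the word of length zero. Let $Q_m$ be the orthogonal projection of $L^2(M)\otimes L^2(M)$ that retains the words of length at most $m$ in the second factor. In particular, $Q_0=\mathrm{id}\otimes\tau$.

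We say that an element of $\mathcal N$ has *order at most $m$* if it is a finite sum of tensors $u\otimes v$ in which $v$ is a product of at most $m$ elements of $\bigcup_kA_k$.

**Lemma 2.1.** *Every $a$ in the algebraic free product satisfies*
$$\|Q_m\delta a\|_2\le\sqrt{2(m+1)}\,\|a\|_2 .$$
*If $T$ has order at most $m$, then $Q_0(\xi T)=Q_0((Q_m\xi)T)$ for every $\xi\in L^2(M)\otimes L^2(M)$.*

*Proof.* For a reduced word,
$$\delta_k(a_1\cdots a_r)=\sum_{j=0}^r\big(1_{k_j=k}-1_{k_{j+1}=k}\big)\,a_1\cdots a_j\otimes a_{j+1}\cdots a_r ,$$
where the indicators involving $k_0$ and $k_{r+1}$ are zero. On the span of the words with a given pattern $(k_1,\dots,k_r)$, cutting at position $j$ is an isometry. Different pairs consisting of a pattern and a cut have orthogonal ranges. At most $m+1$ cuts survive $Q_m$, and each occurs for at most two values of $k$. This proves the inequality.

For the second assertion, note that $\tau(vb)=0$ when $v$ is a product of at most $m$ elements of $\bigcup_k A_k$ and $b$ is a reduced word of length greater than $m$. $\square$

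Let $\mathcal B=M_d(1\otimes M^{op})$, and let $E:M_d(\mathcal N)\to\mathcal B$ be the conditional expectation that applies $\tau$ to the first factor. The operators $\Delta_1,\dots,\Delta_n$ are free with amalgamation over $\mathcal B$. We need subordination on the negative half-line.

**Lemma 2.2.** *For $\varepsilon>0$, put $y=E(\varepsilon+\Delta)^{-1}$. There are selfadjoint elements $\omega_k\in\mathcal B$, analytic in $\varepsilon$, such that $\omega_k+\Delta_k$ is positive and invertible and*
$$E(\omega_k+\Delta_k)^{-1}=y,\qquad \sum_k\omega_k=\varepsilon+(n-1)y^{-1}.\tag{2.3}$$
*Moreover,*
$$\operatorname{Tr}\log(\varepsilon+\Delta)=\sum_k\operatorname{Tr}\log(\omega_k+\Delta_k)+(n-1)\operatorname{Tr}\log y.\tag{2.4}$$

*Proof.* Let $E_k$ be the trace-preserving conditional expectation onto $W^*(\mathcal B,\Delta_k)$. The function
$$\omega_k(\varepsilon)=\big(E_k(\varepsilon+\Delta)^{-1}\big)^{-1}-\Delta_k$$
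is analytic on $\mathbb C\setminus(-\infty,0]$, and it equals $\varepsilon+O(1)$ at infinity. Voiculescu's subordination theorem [26] says that its values at nonreal points belong to $\mathcal B$. The same then holds for $\varepsilon>0$ by continuity.

The first identity in (2.3) follows from the definition. For large $\varepsilon$, the second is the additivity of the $\mathcal B$-valued $R$-transform. It extends to all $\varepsilon>0$ by analyticity.

By (2.3), the derivative of the right side of (2.4) is
$$\operatorname{Tr}\Big(y\sum_k\omega_k'\Big)-(n-1)\operatorname{Tr}\big(y\,(y^{-1})'\big)=\operatorname{Tr}y .$$
This is also the derivative of the left side. Both sides equal $d\log\varepsilon+o(1)$ as $\varepsilon\to\infty$, so they agree. $\square$

The scalar version of (2.4) appears in [3].

## 3. Nondegeneracy Results for Free Sums

We first put a well spread tuple in a normal form. For commuting tuples this is the existence of the scatter matrix of Kent and Tyler [13].

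**Lemma 3.1.** *Let $X$ be well spread, and let $\hat X$ be the column $(1,X_1,\dots,X_d)^T$. There is a positive invertible matrix $C\le1$ in $M_{d+1}(\mathbb C)$ such that $a=\hat X^*C\hat X\le1$ and the column $U=C^{1/2}\hat Xa^{-1/2}$ satisfies*
$$U^*U=1,\qquad \tau(UU^*)=\frac1{d+1}I .$$

*Proof.* Since $\hat X^*\hat X\ge1$, the operator $a$ is invertible for every positive invertible $C$. Consider the scale-invariant function
$$\psi(C)=\tau\log(\hat X^*C\hat X)-\frac1{d+1}\log\det C .$$
We claim that it attains its minimum.

Let $P\ne0,1$ be a projection in $M_{d+1}(\mathbb C)$. By hypothesis, the support of $\hat X^*P\hat X$ has trace greater than $\operatorname{rank}P/(d+1)$. Hence
$$\tau\big(1_{(\sigma,\infty)}(\hat X^*P\hat X)\big)>\frac{\operatorname{rank}P}{d+1}+\sigma\tag{3.1}$$
for all small $\sigma>0$. The left side is lower semicontinuous in $P$, and these projections form a compact set. Therefore a single $\sigma\in(0,1)$ works for all $P$.

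Let $c_0\ge\dots\ge c_d$ be the eigenvalues of $C$, and let $P_j$ be the projection onto the span of the first $j$ eigenvectors. We have $a\ge c_d$ and $a\ge c_{j-1}\hat X^*P_j\hat X$. By functional calculus,
$$\log(a/\sigma)\ge\log c_d+\sum_{j=1}^d\log(c_{j-1}/c_j)\,1_{(\sigma c_{j-1},\infty)}(a).$$
Take traces and use (3.1). Summation by parts gives
$$\tau\log(a/\sigma)\ge\frac1{d+1}\log\det C+\sigma\log(c_0/c_d).$$
Thus $\psi(C)\ge\log\sigma+\sigma\log(c_0/c_d)$, which proves the claim.

At a minimum, differentiation yields $\tau(\hat Xa^{-1}\hat X^*)=C^{-1}/(d+1)$. This is the required identity for $UU^*$. Multiplying $C$ by a small constant leaves $U$ unchanged and ensures that $C\le1$ and $a\le1$. $\square$

The point of the next inequality is that its constant does not depend on the operator-valued weight $y$.

**Lemma 3.2.** *There is a constant $K$ such that, for every $k$ and every positive $y\in\mathcal B$,*
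$$\tau_2\log(1+v_k^*yv_k)\ge\frac1{d+1}\operatorname{Tr}\log(1+y)-K .$$

*Proof.* Apply Lemma 3.1 to $X=X^{(k)}$, and place $\hat X$, $a$ and $U$ in the first tensor factor. Then $v_k=L\hat X$, where $L$ is the $d\times(d+1)$ matrix whose first column is $(-1\otimes X_i)_i$ and whose remaining columns form the identity matrix. The entries of $L$ belong to the second factor, and $LC^{-1}L^*\ge1$.

Put $\hat y=C^{-1/2}L^*yLC^{-1/2}$. Since $a\le1$,
$$1+v_k^*yv_k\ge a^{1/2}U^*(1+\hat y)Ua^{1/2}.$$
The Fuglede–Kadison determinant is multiplicative, and the logarithm is operator concave. Therefore
$$\tau_2\log(1+v_k^*yv_k)\ge\tau\log a+\tau_2\big(U^*\log(1+\hat y)\,U\big).$$
The entries of $UU^*$ and those of $\hat y$ lie in different tensor factors. By Lemma 3.1, the last term equals $\frac1{d+1}\operatorname{Tr}\log(1+\hat y)$. Finally,
$$\operatorname{Tr}\log(1+\hat y)=\operatorname{Tr}\log\big(1+y^{1/2}LC^{-1}L^*y^{1/2}\big)\ge\operatorname{Tr}\log(1+y).\qquad\square$$

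We now bound the determinant of $\Delta$. The intermediate estimate (3.2) is a capacity bound in the spirit of Gurvits [11]. For semicircular operators, compare Mai and Speicher [14].

**Theorem 3.3.** *If $n\ge d+1$, then $\Delta$ has no kernel and $\operatorname{Tr}|\log\Delta|<\infty$.*

*Proof.* Fix $\varepsilon>0$, and take $y$ and $\omega_k$ from Lemma 2.2. Put $h_k=y^{-1}-\omega_k\in\mathcal B$. Concavity of $\operatorname{Tr}\log$ and (2.3) give
$$\operatorname{Tr}\log(y^{-1}+\Delta_k)\le\operatorname{Tr}\log(\omega_k+\Delta_k)+\operatorname{Tr}(yh_k).$$
Also by (2.3), $\sum_k\operatorname{Tr}(yh_k)=\operatorname{Tr}(1-\varepsilon y)\le d$. Moreover,
$$\operatorname{Tr}\log(y^{-1}+\Delta_k)=\tau_2\log(1+v_k^*yv_k)-\operatorname{Tr}\log y .$$
Substitution in (2.4) yields
$$\operatorname{Tr}\log(\varepsilon+\Delta)\ge\sum_k\tau_2\log(1+v_k^*yv_k)-\operatorname{Tr}\log y-d.\tag{3.2}$$
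By Lemma 3.2, the right side is at least
$$\frac n{d+1}\operatorname{Tr}\log(1+y)-\operatorname{Tr}\log y-nK-d\ \ge\ -nK-d .$$
Let $\varepsilon\downarrow0$ and apply monotone convergence. $\square$

With more summands we obtain a spectral gap.

**Theorem 3.4.** *If $n\ge4d+5$, then $\Delta$ is invertible.*

*Proof.* Choose $s$ with $4<s<n/(d+1)$. On positive invertible matrices $C\in M_d(\mathbb C)$, consider
$$\sum_k\tau_2\log(1+v_k^*Cv_k)-s\log\det C .$$
By Lemma 3.2, this is at least $\frac n{d+1}\log\det(1+C)-s\log\det C-nK$. It therefore tends to infinity as $C$ leaves compact sets, and it has a minimum. For a minimizing $C$, put
$$\Pi_k=C^{1/2}v_k(1+v_k^*Cv_k)^{-1}v_k^*C^{1/2}.$$
Then $0\le\Pi_k\le1$ and $\Pi_k\le C^{1/2}\Delta_kC^{1/2}$. The vanishing of the derivative at $C$ says that $\sum_k\tau_2(\Pi_k)=sI$.

Let $e_k$ be the projection of $L^2(M)$ onto the closed span of the reduced words that do not begin with a letter from $A_k$. Define $e_k'$ in the same way, using the last letter, and put $f_k=e_k\otimes e_k'$. A word has at most one first letter and one last letter, so
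$$\sum_k(1-f_k)\le2 .$$
The entries of $\Pi_k$ belong to $A_k\bar\otimes A_k^{op}$. Hence, as operators on $(L^2(M)\otimes L^2(M))^d$,
$$f_k\Pi_kf_k=\tau_2(\Pi_k)f_k .$$
The scalar matrix $\tau_2(\Pi_k)$ is at most $1$ and commutes with $f_k$. For a unit vector $\Xi$, it follows that
$$\sum_k\|\Pi_k^{1/2}f_k\Xi\|^2\ge s-2,\qquad \sum_k\|\Pi_k^{1/2}(1-f_k)\Xi\|^2\le2 .$$
The triangle inequality now gives
$$C^{1/2}\Delta C^{1/2}\ge\sum_k\Pi_k\ge\big(\sqrt{s-2}-\sqrt2\,\big)^2>0.\qquad\square$$

## 4. Free Entropy of Free Sums

Fix $R$ larger than all the norms $\|X_i^{(k)}\|$, and put $\beta=4ndR^2$, so that $\|\Delta\|\le\beta$. We use the following approximate right inverse of $J$ and its remainder:
$$T_m=\beta^{-1}J^*\sum_{j=0}^{m-1}(1-\Delta/\beta)^j,\qquad R_m=(1-\Delta/\beta)^m .$$
The entries of $T_m$ have order at most $m$. Since $0\le1-R_m\le\min(1,m\Delta/\beta)$, we have
$$JT_m+R_m=1,\qquad T_m^*T_m\le m/\beta.\tag{4.1}$$
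For $0<t\le1$, set
$$m=\lceil t^{-1/4}\rceil,\qquad \phi(t)=\Big(2m\sqrt{d/\beta}+t^{-1/2}\|R_m\|_2\Big)^2 .$$

**Lemma 4.1.** *If $n\ge d+1$, then $\int_0^1\phi(t)\,dt<\infty$.*

*Proof.* The function $m^2\le4t^{-1/2}$ is integrable. Also $\|R_m\|_2^2\le\operatorname{Tr}\exp(-2t^{-1/4}\Delta/\beta)$. For $0<\lambda\le\beta$,
$$\int_0^1\exp(-2t^{-1/4}\lambda/\beta)\,\frac{dt}t=4\int_{\lambda/\beta}^\infty e^{-2u}\,\frac{du}u\le4+4\log(\beta/\lambda).$$
Integrate against the spectral distribution of $\Delta$ and apply Theorem 3.3. $\square$

**Theorem 4.2.** *If $n\ge d+1$, then $\chi^*(Z)>-\infty$.*

*Proof.* It suffices to show that $\Phi^*(Z_t)\le\phi(t)$. Take polynomials with $\sum_j\|p_j(Z_t)\|_2^2\le1$, and let $P_{ji}=(\partial_ip_j)(Z_t)$. By (2.1), we must estimate
$$\operatorname{Tr}P=\operatorname{Tr}(PJT_m)+\operatorname{Tr}(PR_m).$$

By (2.2), the $j$th row of $PJ$ is $\delta(p_j(Z_t))$. Lemma 2.1 allows us to apply $Q_m$ to this row without changing the first trace. Together with (4.1), it gives
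$$|\operatorname{Tr}(PJT_m)|\le\sqrt{2(m+1)}\,\|T_m\|_2\le2m\sqrt{d/\beta}.$$

For $u,v\in A_1*\dots*A_n$, semicircular integration by parts gives
$$\tau_2\big(P_{ji}\,(u\otimes v)\big)=t^{-1/2}\,\tau\big(p_j(Z_t)\,vS_iu\big).$$
By freeness, the maps $u\otimes v\mapsto vS_iu$ are $L^2$-isometries, with orthogonal ranges for different $i$. Hence $|\operatorname{Tr}(PR_m)|\le t^{-1/2}\|R_m\|_2$. $\square$

For microstates we run the same argument on a random matrix model. Bernstein's inequality on the unitary group replaces Lemma 2.1. The passage through de Bruijn's identity is like the one in [12], although the inequality we need goes in the opposite direction.

**Theorem 4.3.** *If $n\ge d+1$ and every $X^{(k)}$ has matricial microstates, then $\chi(Z)>-\infty$.*

*Proof.* Choose deterministic tuples $X^{(k),N}\in\mathbb H_N^d$ of norm at most $R$ that converge in moments to $X^{(k)}$. Let $U_1,\dots,U_n$ be independent Haar unitaries. Let $G\in\mathbb H_N^d$ be independent of them, with independent centered Gaussian coordinates of variance $1/N$. Put
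$$Y^{(k)}=U_kX^{(k),N}U_k^*,\qquad Z_t^N=\sum_kY^{(k)}+\sqrt t\,G .$$
By asymptotic freeness [21], the joint moments of $Y^{(1)},\dots,Y^{(n)},G$ converge in probability to those of $X^{(1)},\dots,X^{(n)},S$.

Let $I_N(t)$ be the classical Fisher information of $Z_t^N$. Thus $I_N(t)^{1/2}$ is the supremum of $|\mathbb E\operatorname{div}f(Z_t^N)|$ over the smooth, compactly supported vector fields $f$ on $\mathbb H_N^d$ with $\mathbb E|f(Z_t^N)|^2\le1$. We claim that
$$\limsup_{N\to\infty}N^{-3}I_N(t)\le\phi(t).\tag{4.2}$$

Under the rotations $U_k\mapsto e^{\mathrm isH_k}U_k$, the derivative of $Z_t^N$ is the real linear map
$$J_N:\mathbb H_N^n\to\mathbb H_N^d,\qquad (J_NH)_i=\sum_k\mathrm i\,[H_k,Y_i^{(k)}].$$
We have $(J_NJ_N^*\Xi)_i=\sum_{j,k}[Y_i^{(k)},[Y_j^{(k)},\Xi_j]]$. This is the matrix $\Delta$ evaluated at the $Y^{(k)}$, with $a\otimes b$ acting by $H\mapsto aHb$. Define $T$ and $R_m^N$ from $J_N$ by the formulas for $T_m$ and $R_m$. Then (4.1) holds for these maps. In Hilbert–Schmidt norm,
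$$\|T\|_{HS}^2\le dN^2m/\beta,\qquad N^{-2}\,\mathbb E\|R_m^N\|_{HS}^2\to\|R_m\|_2^2 .$$
Writing $\operatorname{tr}$ for the trace of a real linear map, we have
$$\mathbb E\operatorname{div}f(Z_t^N)=\mathbb E\operatorname{tr}(Df\,J_NT)+\mathbb E\operatorname{tr}(Df\,R_m^N).\tag{4.3}$$

The matrix $Df\,J_N$ consists of the invariant derivatives $\nabla_\alpha$ of $f(Z_t^N)$ on $U(N)^n$, taken along an orthonormal basis of $\mathbb H_N^n$. The entries of $T$ are polynomials of degree at most $r=4m$ in the entries of the $U_k$ and $\overline{U_k}$. Let $\mathcal P$ be the orthogonal projection of $L^2(U(N)^n)$ onto the polynomials of degree at most $r$. Its range is translation invariant, so $\mathcal P$ commutes with each $\nabla_\alpha$.

On a tensor product of at most $r$ standard and conjugate representations, the Casimir operator is at most $r(N+r)$. Indeed, each factor contributes $N$. Each ordered pair of factors of the same kind contributes a flip, and each mixed pair contributes a negative operator. Consequently,
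$$\sum_\alpha\|\nabla_\alpha\mathcal Pg\|_{L^2}^2\le r(N+r)\|g\|_{L^2}^2 .$$
For fixed $G$, we may apply $\mathcal P$ to $f(Z_t^N)$ in the first term of (4.3) without changing its value. By the Cauchy–Schwarz inequality, that term is at most
$$\sqrt{4m(N+4m)}\;N\sqrt{dm/\beta}$$
in absolute value.

Gaussian integration by parts turns the second term of (4.3) into $Nt^{-1/2}\,\mathbb E\langle f(Z_t^N),R_m^NG\rangle$. Its absolute value is at most $(N/t)^{1/2}(\mathbb E\|R_m^N\|_{HS}^2)^{1/2}$. These two bounds prove (4.2).

Let $h$ denote differential entropy, and put $h_N(t)=N^{-2}h(Z_t^N)+\frac d2\log N$. De Bruijn's identity and the Gaussian comparison give
$$h_N'(t)=\tfrac12N^{-3}I_N(t)\le\frac d{2t},\qquad h_N(1)\ge\frac d2\log(2\pi e).$$
By (4.2) and Fatou's lemma, for every $\varepsilon\in(0,1)$,
$$\liminf_Nh_N(\varepsilon)\ge h_0:=\frac d2\log(2\pi e)-\frac12\int_0^1\phi(t)\,dt>-\infty .$$

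Now fix microstate spaces $\Gamma=\Gamma_{nR+3}(Z;q,\eta,N)$, with $q$ and $\eta$ arbitrary. For sufficiently small fixed $\varepsilon$, the probability $\pi_N$ that $Z_\varepsilon^N\notin\Gamma$ tends to zero. Conditionally on $\Gamma$, the entropy of $Z_\varepsilon^N$ is at most $\log\operatorname{vol}\Gamma$. Conditionally on the complement, its second moment is $O(N/\pi_N)$, and its entropy is at most that of a Gaussian with this second moment. Conditioning on the event changes entropy by at most $\log2$. Hence
$$h_N(\varepsilon)\le(1-\pi_N)\Big(N^{-2}\log\operatorname{vol}\Gamma+\frac d2\log N\Big)+o(1).$$
It follows that $\chi(Z)\ge h_0$. $\square$

We finish the section by showing that $d$ summands do not suffice.

**Theorem 4.4.** *For $1\le n\le d$, there are free, well spread $d$-tuples $X^{(1)},\dots,X^{(n)}$, each commuting and with finite spectrum, whose sum satisfies $\chi^*(Z)=-\infty$.*

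*Proof.* Let $x_1,\dots,x_n$ be free, each uniformly distributed on a set $\Sigma\subset[-1,1]$ of $q>(d+1)^2$ points. For small $\varepsilon>0$, put
$$X_i^{(k)}=1_{i=k}\,x_k+\varepsilon x_k^{\,i+1}.$$
If $\ell\ne0$ is affine, then $\ell(X^{(k)})$ is a nonzero polynomial in $x_k$ of degree at most $d+1$. Its kernel has trace at most $(d+1)/q<1/(d+1)$. Thus each summand is well spread.

We have $(Z_1,\dots,Z_n)=x+\varepsilon P(x)$ for a fixed $n$-tuple of polynomials $P$. Consider the Banach algebra of noncommutative power series in $z_1,\dots,z_n$ with norm $\sum_w|c_w|3^{|w|}$. For small $\varepsilon$, the contraction principle gives a solution of $g=z-\varepsilon P(g)$ in this algebra, with $\|g_i-z_i\|=O(\varepsilon)$.

The operator tuples $g(Z)$ and $x$ both solve $u=(Z_1,\dots,Z_n)-\varepsilon P(u)$ in the ball of radius $4$. The contraction principle therefore gives $g(Z)=x$. Decreasing $\varepsilon$, we may assume that $\|Z_i\|\le2$ and $\|(\partial_1g_1)(Z)-1\otimes1\|\le1/2$.

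Choose a polynomial $f$ with $f=0$ and $f'=1$ on $\Sigma$, and let $F=f(g_1)$. Then $F(Z)=0$, so $\|F(Z_t)\|=O(\sqrt t)$. The difference quotient $(\partial f)(x_1)$ is the indicator of the diagonal of $\Sigma\times\Sigma$, a projection of trace $1/q$. By the chain rule,
$$\big|\tau_2((\partial_1F)(Z))\big|=\big|\tau_2\big((\partial f)(x_1)\,(\partial_1g_1)(Z)\big)\big|\ge\frac1{2q}.$$
By continuity, the same quantity at $Z_t$ is at least $1/(4q)$ for small $t$. Applying (2.1) to truncations of $F$, we obtain $\Phi^*(Z_t)\ge c/t$ for small $t$, with $c>0$. Hence $\chi^*(Z)=-\infty$. $\square$

By the facts listed in Section 2, this $Z$ also has $\chi(Z)=-\infty$ and $\Phi^*(Z)=\infty$, and it has no divisor $\gamma_t$ with $t>0$.

## 5. Semicircular Divisors of Free Sums

**Definition 5.1.** Let $t>0$. A $d$-tuple $X$ is *$t$-regular* if every polynomial $p$ satisfies
$$t\sum_{j=1}^d\big\|(\mathrm{id}\otimes\tau)\big((\partial_jp)(X)\big)\big\|_2^2\le\|p(X)\|_2^2 .$$

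Dabrowski [8] proved an inequality of this type, with the operator norm of $p(X)$ on the right, for tuples of finite Fisher information. We need the $L^2$ norm.

**Lemma 5.2.** *If $n\ge4d+5$, then $Z$ is $t$-regular for some $t>0$.*

*Proof.* By Theorem 3.4, $\Delta\ge\kappa$ for some $\kappa\in(0,\beta)$. Put
$$V_j=\beta^{-1}J^*(1-\Delta/\beta)^j .$$
The entries of $V_j$ have order at most $j+1$, and $\|V_j\|\le\beta^{-1/2}(1-\kappa/\beta)^j$. Also $J\sum_jV_j=1$. Thus (2.2) gives
$$(\partial p)(Z)=\sum_{j\ge0}\delta(p(Z))\,V_j .$$
Apply $Q_0$ and use both parts of Lemma 2.1:
$$\|Q_0(\partial p)(Z)\|_2\le\sum_{j\ge0}\|Q_{j+1}\delta(p(Z))\|_2\,\|V_j\|\le\beta^{-1/2}\sum_{j\ge0}\sqrt{2(j+2)}\,(1-\kappa/\beta)^j\;\|p(Z)\|_2 .$$
The series converges. $\square$

By (2.1), a $t$-regular tuple satisfies $\Phi^*\le d/t$. This proves part (2) of Theorem 1.2.

The next theorem converts regularity into divisibility. The transform identity at the end of its proof is related to Nica's identities for subordination distributions [17]. The essential point here is positivity, which comes from the construction of $\tilde X$.

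**Theorem 5.3.** *If $X$ and $Y$ are free and both are $t$-regular, then $\gamma_t$ divides the law of $X+Y$.*

*Proof.* During the proof we allow bounded selfadjoint tuples in vector states that need not be tracial. Fix small selfadjoint matrices $B_1,\dots,B_d\in M_N(\mathbb C)$. For a tuple $W$ in a state $\varphi$, and for $b$ near $1$, put
$$G_W(b)=(\mathrm{id}\otimes\varphi)\Big(b\otimes1-\sum_iB_i\otimes W_i\Big)^{-1},\qquad F_W(b)=G_W(b)^{-1}.$$
The map $F_W$ is close to the identity. Its local inverse is expressed through the free cumulants by
$$F_W^{\langle-1\rangle}(w)-w=\sum_{r\ge1}\ \sum_{i_1,\dots,i_r}\kappa(W_{i_1},\dots,W_{i_r})\,B_{i_1}w^{-1}B_{i_2}\cdots w^{-1}B_{i_r}.\tag{5.1}$$
As $N$ and the $B_i$ vary, these functions determine all the cumulants. For $\sqrt tS$, the inverse is
$$H(w)=w+t\sum_iB_iw^{-1}B_i .$$

We first construct a tuple $\tilde X$ with $F_{\tilde X}=H\circ F_X$. Write $L^2(W^*(X))=\mathbb C1\oplus\mathcal H$, and let
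$$X_i=\begin{pmatrix}m_i&\xi_i^*\\ \xi_i&\Lambda_i\end{pmatrix}$$
be the corresponding matrix of left multiplication. By regularity, the formula
$$D_j\,p(X)=(\mathrm{id}\otimes\tau)\big((\partial_jp)(X)\big)$$
defines bounded operators. The Leibniz rule gives $D_j1=0$ and $D_j(X_i\zeta)=X_iD_j\zeta+1_{i=j}\,\tau(\zeta)1$.

Restrict $D_j$ to $\mathcal H$. Then
$$D_j\Lambda_i=X_iD_j,\qquad D_j\xi_i=1_{i=j}\,1 .$$
Since $\Lambda_i$ and $X_i$ are selfadjoint, the operator $K=t\sum_jD_j^*D_j$ on $\mathcal H$ commutes with every $\Lambda_i$. Regularity says that $0\le K\le1$. We may therefore define
$$\tilde\xi_i=(1-K)^{1/2}\xi_i,\qquad \tilde X_i=\begin{pmatrix}m_i&\tilde\xi_i^*\\ \tilde\xi_i&\Lambda_i\end{pmatrix},$$
and we use the state given by the vector $1$. For every polynomial $p$,
$$\langle p(\Lambda)\tilde\xi_j,\tilde\xi_i\rangle=\langle p(\Lambda)\xi_j,\xi_i\rangle-t\,1_{i=j}\,\tau(p(X)).$$
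By the Schur complement formula,
$$F_X(b)=b-\sum_im_iB_i-\sum_{i,j}(B_i\otimes\xi_i^*)\Big(b\otimes1-\sum_lB_l\otimes\Lambda_l\Big)^{-1}(B_j\otimes\xi_j),$$
and the same formula holds for $\tilde X$. Expanding the resolvent in a power series, we obtain
$$F_{\tilde X}(b)=F_X(b)+t\sum_iB_iG_X(b)B_i=H(F_X(b)).$$

Construct $\tilde Y$ in the same way. Let $W$ be the sum of free copies of $\tilde X$ and $\tilde Y$, acting on the free product Hilbert space $\mathcal K$ with distinguished unit vector $\Omega$. Let $P_\Omega$ be the projection onto $\mathbb C\Omega$. On $L^2(W^*(S))\otimes\mathcal K$, with the state given by $1\otimes\Omega$, define
$$Z_i'=\sqrt t\,S_i\otimes P_\Omega+1\otimes W_i .$$
This is the usual model of a monotone sum. Taking the Schur complement with respect to $1\otimes P_\Omega$ gives $F_{Z'}=F_{\sqrt tS}\circ F_W$. Equivalently, $F_W=H\circ F_{Z'}$.

Additivity of cumulants gives $F_W^{\langle-1\rangle}=F_{\tilde X}^{\langle-1\rangle}+F_{\tilde Y}^{\langle-1\rangle}-\mathrm{id}$. Composing on the right with $H$, we find
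$$F_{Z'}^{\langle-1\rangle}=F_X^{\langle-1\rangle}+F_Y^{\langle-1\rangle}-H .$$
By (5.1), the cumulants of $Z'$ are those of $X+Y$ minus those of $\gamma_t$. In particular they are invariant under cyclic permutations, so the distribution of $Z'$ is tracial. It is positive and bounded by construction. It is therefore a law, and its free convolution with $\gamma_t$ is the law of $X+Y$. $\square$

*Proof of Theorem 1.2.* Part (1) consists of Theorems 4.2 and 4.3, and part (2) was proved above. If $n\ge8d+10$, divide the summands into two groups, each with at least $4d+5$ members. By Lemma 5.2, the two partial sums are $t$-regular for a common $t>0$. Theorem 5.3 gives (3). The final assertion follows from Theorem 4.4. $\square$

## 6. Applications

We begin with the arithmetic of laws. A law is *indecomposable* if it is not a point mass and is not the free convolution of two laws that are not point masses. In the next theorem, the existence of a decomposition follows the argument of [27]. The bound on the number of well spread factors is a consequence of Theorem 1.2.

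**Theorem 6.1.** *Every law in $d$ variables has a finite or countable decomposition*
$$\mu=\mu_0\boxplus\mu_1\boxplus\mu_2\boxplus\cdots,$$
*convergent in moments, in which $\mu_0$ is infinitely divisible, each $\mu_j$ with $j\ge1$ is indecomposable, and at most $8d+9$ of these indecomposable factors are well spread.*

*Proof.* After a translation, we may work only with centered laws. The total variance $V(\nu)=\sum_i\nu(x_i^2)$ is additive, and it vanishes only at the point mass.

By [27, Theorem 3.2], the support of a divisor of a compactly supported measure on $\mathbb R$ has diameter no greater than the support of that measure. Applying this to each coordinate, we see that the centered divisors of $\mu$ have uniformly bounded norms. They therefore form a compact set, on which divisibility is a closed relation. For any such divisor $\nu$ and any word $w$ of length at least two, the moment-cumulant formula gives
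$$|\nu(w)|\le C_wV(\nu),\qquad |\kappa_\nu(w)-\nu(w)|\le C_wV(\nu)^2.\tag{6.1}$$

Choose the largest $t\ge0$ for which $\gamma_t$ divides $\mu$, and write $\mu=\gamma_t\boxplus\rho_0$. If $\rho_j$ has an indecomposable divisor, write $\rho_j=\mu_{j+1}\boxplus\rho_{j+1}$, where $\mu_{j+1}$ is indecomposable and $V(\mu_{j+1})$ is at least half the supremum over all such divisors. Otherwise, stop.

The series $\sum_jV(\mu_j)$ converges. By (6.1), the remainders converge to a law $\rho$ that divides every $\rho_j$. The choice of the $\mu_j$ shows that $\rho$ has no indecomposable divisor.

It follows that every nontrivial divisor of $\rho$ has nontrivial divisors of arbitrarily small variance. Given $\eta>0$, a divisor of $\rho$ with maximal variance subject to $V\le\eta$ must therefore have variance $\eta$ or be equal to $\rho$. Repeating this observation, we write $\rho$ as a finite convolution of laws with $V\le\eta$.

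Let $\eta\to0$. By (6.1), on words of length at least two, $\kappa_\rho$ is a limit of sums of positive functionals. Hence $\kappa_\rho(p^*p)\ge0$ for every polynomial $p$ without constant term. The Fock space construction [18, Lecture 13] then realizes every positive multiple of $\kappa_\rho$ as the cumulants of a law. Thus $\rho$ is infinitely divisible, and so is $\mu_0=\gamma_t\boxplus\rho$.

If $8d+10$ of the factors $\mu_j$ were well spread, Theorem 1.2 would give a divisor $\gamma_s$ of $\rho_0$ with $s>0$. This contradicts the maximality of $t$. $\square$

For singular laws there is a sharp bound, and it holds for every decomposition.

**Corollary 6.2.** *If $\chi^*(\mu)=-\infty$, then every finite decomposition of $\mu$ has at most $d$ well spread factors. This applies in particular to the law of any tuple satisfying a nonzero polynomial relation. Among laws with $\chi^*=-\infty$, the bound $d$ is attained.*

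*Proof.* Combine part (1) of Theorem 1.2 with the monotonicity of $\chi^*$ under free convolution. A tuple with finite $\chi^*$ has full non-microstates entropy dimension, so it satisfies no polynomial relation [15]. The bound is attained in Theorem 4.4. $\square$

Finally, Theorem 1.2 gives information about the von Neumann algebra generated by the sum alone. For $d\ge2$, a tuple with finite microstates entropy generates a $\mathrm{II}_1$ factor that has no Cartan subalgebra and does not have property $\Gamma$ [23]. This factor is also prime [9].

**Corollary 6.3.** *Let $d\ge2$. The sum of $d+1$ or more free, well spread $d$-tuples with matricial microstates generates a prime $\mathrm{II}_1$ factor that has no Cartan subalgebra and does not have property $\Gamma$.*

For example, let $N_1,N_2,N_3$ be $*$-free bounded normal operators. Suppose that each spectral distribution gives mass less than $1/3$ to every point and less than $2/3$ to every line. Then the real and imaginary parts of $N_1+N_2+N_3$ have finite joint free entropy, and Corollary 6.3 applies to the algebra generated by this one operator. By Theorem 4.4, two such normal operators can have a sum with entropy $-\infty$.
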